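\documentclass[a4paper,twoside]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\IV}{\mathbf{IV}}
\newcommand{\Hm}{\mathscr{H}}
\newcommand{\Lm}{\mathscr{L}}
\newcommand{\dens}{\boldsymbol{\Theta}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\var}{\mathbf{v}}
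\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\res}{\mathop{\llcorner}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\trace}{trace}

\begin{document}

\title{The structure of sets of finite perimeter on varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
De~Giorgi's structure theorem is established on integral varifolds with
locally square integrable mean curvature, in every dimension and codimension
and for arbitrary multiplicity. If the distributional boundary of a set is a
measure, then this measure is rectifiable of codimension one. At almost all of
its points the varifold and the set have unique tangent cones, which consist
of finitely many half-planes, and the Gauss Green formula holds with the sum
of the conormals.

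This solves a problem which Menne raised for stationary varifolds. It also
covers varifolds whose singular set has positive measure. As an application, a
coarea formula with rectifiable level sets is obtained for functions of
bounded variation on such varifolds.
\end{abstract}

\section*{Introduction}

\subsection*{Overview}
Menne \cite{Men16} bases the calculus of weakly differentiable functions on a
varifold $V$ on the \emph{distributional $V$ boundary} of a set $E$,
\[
 V\,\partial E=(\delta V)\res E-\delta(V\res E\times\G(n,m)).
\]
The sets for which $V\,\partial E$ is representable by integration are the
sets of locally finite perimeter of this theory. In Euclidean space such sets
are useful because of De~Giorgi's theorem \cite{DG55}: their boundary is
rectifiable, and almost everywhere it blows up to a half-space. On varifolds,
Menne obtains such a description in two cases. In the first, $V$ is integral,
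has bounded mean curvature and is regular outside an $\Hm^{m-1}$ null set
\cite[\S5]{Men16}. The second concerns almost all superlevel sets of a weakly
differentiable function \cite[12.2]{Men16}. In the last remark of
\cite[\S5]{Men16} he singles out the case of general sets on a stationary
integral varifold as difficult, since so little is known about such a varifold
near $\Hm^{m-1}$ almost all points.

The present paper settles this problem under a hypothesis much weaker than
stationarity.

\subsection*{Description of results}
\begin{citing}[General hypothesis]
Let $m\le n$ be positive integers, let $U$ be open in $\R^n$, and let $V$ be
an $m$ dimensional integral varifold in $U$ such that
\[
 \delta V(\theta)=-\textstyle\int h\bullet\theta\ud\|V\|
 \quad\text{for $\theta\in\mathscr D(U,\R^n)$},\qquad
 h\in\mathbf L_2^{\mathrm{loc}}(\|V\|,\R^n).
\]
\end{citing}
This class contains the stationary integral varifolds, the integral varifolds
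of finite Willmore energy, and almost all time slices of integral Brakke
flows. By isometric embedding it also contains their counterparts in
Riemannian manifolds.

For $L\in\G(n,m-1)$ and a unit vector $u\in L^\perp$, let $\var(L,u)$ be the
varifold of the half-plane $\{x+\rho u:x\in L,\ \rho>0\}$. A finite sum of such
varifolds with the same $L$ is called a \emph{book with edge $L$}. The image
of a varifold $X$ under $z\mapsto(z-y)/r$ is denoted by $X_{y,r}$.

\begin{citing}[Structure theorem, see \ref{thm:main}]
Suppose $V$ satisfies the general hypothesis, $W$ is an $m$ dimensional
integral varifold in $U$, $\|W\|\le\|V\|$, and $\|\delta W\|$ is a Radon
measure.

Then there exist a countably $(\Hm^{m-1},m-1)$ rectifiable Borel set $B$ and a
nowhere vanishing $\eta\in\mathbf L_1^{\mathrm{loc}}(\Hm^{m-1}\res B,\R^n)$
with
\[
 \delta W(\theta)=-\textstyle\int h\bullet\theta\ud\|W\|
 +\int_B\eta\bullet\theta\ud\Hm^{m-1}
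 \quad\text{for $\theta\in\mathscr D(U,\R^n)$}.
\]
For $\Hm^{m-1}$ almost all $y\in B$, denoting by $L$ the approximate tangent
plane of $|\eta|\,\Hm^{m-1}\res B$ at $y$, there are finitely many unit vectors
$u_i\in L^\perp$ and integers $0\le p_i\le q_i$ such that
\[
 \lim_{r\to0+}V_{y,r}=\sum_iq_i\var(L,u_i),\quad
 \lim_{r\to0+}W_{y,r}=\sum_ip_i\var(L,u_i),\quad
 \eta(y)=-\sum_ip_iu_i.
\]
\end{citing}
Taking $W=V\res E\times\G(n,m)$ gives the theorem asked for.
\begin{citing}[Gauss Green theorem, see \ref{cor:gauss}]
Suppose $V$ satisfies the general hypothesis, $E$ is $\|V\|$ measurable, and
$V\,\partial E$ is representable by integration.

Then $V\,\partial E(\theta)=-\int_B\eta\bullet\theta\ud\Hm^{m-1}$, where $B$ is
countably $(\Hm^{m-1},m-1)$ rectifiable and $\eta(y)$ is the sum of the
exterior conormals of the half-planes which form the unique blow-up of $E$ at
$y$.
\end{citing}
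The coarea formula with rectifiable level sets then extends to the functions
of bounded variation proposed in \cite[8.10]{Men16}, see \ref{cor:coarea}.

The hypothesis on $\delta V$ cannot be reduced to $\|\delta V\|$ being a Radon
measure, by the example in \cite[12.3]{Men16}. Nor may $W$ have real
multiplicity, as a Cantor function on a plane shows.

\subsubsection*{Earlier work}
The closest results known to us, besides those of \cite{Men16}, are due to
De~Masi \cite{DM21} and to Wang and Zhang \cite{WZ25}. They concern varifolds
with free or capillary boundary and give rectifiability of the part of the
boundary measure on which the lower $m-1$ dimensional density is positive and
the upper one finite. The main task here is to show that there is no other
part.

Naber and Valtorta \cite{NV20} proved that the points without a planar tangent
cone form an $m-1$ rectifiable set if the mean curvature is bounded. This says
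nothing about points with a planar tangent cone of higher multiplicity. Recent
preprints \cite{OAI26a,OAI26b} show that the singular set of a stationary
integral varifold has dimension at most $m-1$. Such a bound does not make a
measure on that set rectifiable, and it fails under the general hypothesis: by
Brakke's example \cite[6.1]{Bra78} the singular set may have positive
$\Hm^m$ measure even if $h$ is bounded. These preprints are not used below.

\subsubsection*{Method}
Let $\mu$ be the singular part of $\|\delta W\|$. At $\mu$ almost all points,
$|h|^2\|V\|$ is negligible compared with $\mu$. Together with a lower bound
for the excess of $V$ in terms of $\mu$, this makes $h$ negligible at
\emph{quadratic} order in the excess. This is where the exponent $2$ enters.

At points where $\mu$ has positive upper $m-1$ dimensional density, the danger
is that books open and close slowly as the scale decreases. This is excluded
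by conservation of the flux of each page.

The points of zero density are the heart of the matter. Let $E_1$ and $E_2$ be
the excesses of $V$ with respect to planes and to harmonic quadrics. Then the
$\mu$ measure of a ball of radius $r$ is controlled by
$r^{m-1}(E_1E_2)^{1/2}$. Up to a set of $\sigma$-finite $\Hm^{m-1}$ measure,
the relevant points in a ball can be covered by smaller balls for which the
sum of these quantities is half as large. Iteration shows that the points of
zero density carry no measure.

The covering is found by linearisation. Small necks between the sheets of $V$
may carry energy into the limit, so that the usual frequency function is not
available. We do not try to rule this out. Instead, the lost energy is
bounded by $v\,\Delta v$, where the subharmonic function $v$ is the limiting
spread of the sheets. This measure disappears under a second blow-up at almost
every zero of $v$ with respect to $\Delta v$, and Hopf's lemma then produces
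the balls needed.

\subsection*{Possible lines of further study}
We do not know whether the exponent $2$ is optimal for $m\ge2$. The argument
does not apply to $h\in\mathbf L_p^{\mathrm{loc}}$ with $p<2$, and no
counterexample with $\|\delta V\|$ absolutely continuous with respect to
$\|V\|$ is given here. The case of sets on varifolds with real multiplicity is
also left open.

\subsection*{Organisation of the paper}
Section \ref{sec:notation} fixes the notation and lists the results quoted.
Sections \ref{sec:two} and \ref{sec:typical} are preparatory. Points of
positive density are treated in Section \ref{sec:positive}, and points of zero
density in Sections \ref{sec:excess}--\ref{sec:covering}. The theorems are
assembled in Section \ref{sec:structure}.

\section{Notation}\label{sec:notation}
We follow Federer \cite{Fed69} and Allard \cite{All72}. Thus $\U(y,r)$ and
$\B(y,r)$ are the open and the closed ball, $\al(m)$ is the volume of the unit
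ball, and $\boldsymbol\beta(n)$ is the Besicovitch constant. Item numbers in
\cite{Men16} refer to the arXiv version.

\paragraph{Conventions.}
Throughout, $k=m-1$. Planes are identified with their orthogonal projections,
and linear maps carry the Hilbert Schmidt norm. Varifolds are integrated in
the variables $(z,S)$, and in integrals with respect to the weight $S$ is the
approximate tangent plane at $z$. For $P,S\in\G(n,m)$ one has
$|P^\perp S|=|S^\perp P|$ and $|PS^\perp P|\le|P^\perp S|^2$, and the Jacobian
$J$ of $P|S$ satisfies
\begin{equation}\label{eq:jac}
 J=1-\tfrac12|P^\perp S|^2+O(|P^\perp S|^4).
\end{equation}
The varifold of $P$ is $\var(P)$, and its multiples are called \emph{planar}.
A metric $\mathbf d$ inducing weak convergence of varifolds in $\R^n$ is fixed.
The relation $a\lesssim b$ means $a\le\Gamma b$, where $\Gamma$ depends only on
the dimensions and on data fixed beforehand. Subsequences are not relabelled,
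and the index of a sequence is often suppressed. The \emph{$5r$ lemma} is the
selection of a disjoint subfamily of a family of balls of bounded radii whose
fivefold enlargements cover the union of the family.

\paragraph{Quoted results.}
We use Allard's constancy, monotonicity and compactness theorems
\cite[4.6\,(3), 5.1, 6.4]{All72}, and the following three statements.

\begin{miniremark}[{Brakke \cite[5.8]{Bra78}, Menne \cite[4.8]{Men13}}]
\label{q:menne}
If $X\in\IV_m(U)$ and $\|\delta X\|$ is a Radon measure, then
$\mathbf h(X,\cdot)$ is $\|X\|$ almost everywhere orthogonal to the tangent
plane. Moreover, $\|X\|$ almost all of $U$ is covered by countably many $m$
dimensional submanifolds of class $2$, on each of which $\mathbf h(X,\cdot)$
agrees $\|X\|$ almost everywhere with the mean curvature of the submanifold.
\end{miniremark}

\begin{miniremark}[Preiss \cite{Pre87}]\label{q:preiss}
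A Radon measure whose $k$ dimensional density exists and is positive and
finite almost everywhere is $k$ rectifiable.
\end{miniremark}

\begin{miniremark}[{Naber and Valtorta \cite[Theorem 3.4]{NV17}, in the form of
Mi\'skiewicz \cite[Theorem 1.1]{Mis18}}]\label{q:reif}
Let $\B(y_i,s_i)$ be disjoint balls in $\B(0,2)$, let
$\sigma=\sum_is_i^k\boldsymbol\delta_{y_i}$, and put
\[
 \beta(y,s)^2=\inf_Ls^{-k-2}\textstyle\int_{\B(y,s)}\dist(z,L)^2\ud\sigma z,
\]
where $L$ ranges over the affine $k$ planes. If
$\int_{\B(x,r)}\int_0^r\beta(y,s)^2s^{-1}\ud s\ud\sigma y\le\Lambda r^k$ for all
$\B(x,r)\subset\B(0,2)$, then $\sigma\,\B(0,1)\lesssim1+\Lambda^{1/2}$.
\end{miniremark}

\section{Two lemmas on integral varifolds}\label{sec:two}
The first lemma bounds the mass in regions where a varifold is sparse. The
second compares the projection of a nearly horizontal varifold with a constant
multiple of Lebesgue measure.

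\begin{lemma}\label{lem:stray}
Suppose $X\in\IV_m(U)$, $\|\delta X\|$ is a Radon measure,
$0<\Lambda,\rho<\infty$, $A\subset A'\subset U$, and
\[
 \B(z,\rho)\subset A',\quad
 \|X\|\,\B(z,\rho)<\exp(-\Lambda\rho)\al(m)\rho^m\qquad\text{for $z\in A$}.
\]

Then $\|X\|(A)\le\boldsymbol\beta(n)\Lambda^{-1}\|\delta X\|(A')$. If
$\delta X=-h\|X\|$, then also
$\|X\|(A)\le\boldsymbol\beta(n)\Lambda^{-2}\int_{A'}|h|^2\ud\|X\|$.
\end{lemma}
\begin{proof}
By \cite[5.1\,(3)]{All72}, each point of $A$ of density at least one is the
centre of a ball of radius at most $\rho$ in which $\|\delta X\|$ exceeds
$\Lambda$ times $\|X\|$. Apply Besicovitch's covering theorem and, for the
second assertion, H\"older's inequality in each ball.
\end{proof}

\begin{remark}\label{rem:stray}
In particular, suppose $X_j\to X$, $\delta X_j=-h_j\|X_j\|$, and $A$ is a
compact set disjoint from $\spt\|X\|$ with neighbourhood $A'$. Then
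$\|X_j\|(A)\lesssim\int_{A'}|h_j|^2\ud\|X_j\|$ for large $j$.
\end{remark}

\begin{lemma}\label{lem:proj}
For $1\le\Lambda<\infty$ there exist $0<\gamma<1/100$ and $\Gamma<\infty$ with
the following property.

Suppose $m\ge2$, $1/4\le R\le1$, $O=\U(0,R)$, $X\in\IV_m(O)$,
$\|X\|(O)\le\Lambda$, $P\in\G(n,m)$, $0<s\le\gamma$, $\omega$ is a Radon
measure with $\|\delta X\|\le\|X\|+\omega/s$, and
\begin{gather*}
 \|\delta X\|(O)+\textstyle\int|P^\perp S|^2\ud X\le s^{m+1},\\
 b=\omega(O)+X\{(z,S):|P^\perp z|>s\text{ or }|P^\perp S|>\gamma\}
 \le\gamma s^{m+1}.
\end{gather*}
Then, for some integer $q\ge0$, the total variation of
$P_\#(J\|X\|)-q\Hm^m\res P$ on $\B(0,R-10s)$ is at most $\Gamma b$.
\end{lemma}
\begin{proof}
Identify $P$ with $\R^m$. Let $\chi$ be a function of $|P^\perp z|$ which
equals $1$ up to $s$, vanishes beyond $2s$, and has gradient of order $1/s$.
On $P\cap\U(0,R-2s)$ define
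\[
 \varrho=P_\#(\chi\|X\|),\quad \Sigma=P_\#(\chi PS^\perp P\|X\|),\quad
 N\Lm^m=P_\#(J\|X\|\res\{|P^\perp z|\le s\}).
\]
By the area formula $N$ is integer valued. Let $\omega'$ be the projection of
the measure whose total mass defines $b$. Testing $\delta X$ with
$\chi\,\theta\circ P$ for $P$ valued $\theta$ gives
$\nabla\varrho=\Div\Sigma+\xi$, where
\[
 |\Sigma|+|\varrho-N\Lm^m|\lesssim\gamma^2\varrho+\omega',\qquad
 |\xi|\lesssim\varrho+\omega'/s .
\]
The total masses of $|\Sigma|$ and $s|\xi|$ are of order at most $s^{m+1}$.
Hence the mollification of $\varrho$ at scale $3s$ has bounded gradient. It is
therefore bounded, and $\varrho\,\B(x,2s)\lesssim s^m$ for $|x|\le R-10s$.

\emph{Given $\Lambda'$, the following holds if $\gamma$ is small. If $t\le s$,
$\varrho\,\B(x,2t)\le\Lambda't^m$ and $\omega'\,\B(x,2t)\le\gamma t^m$, then there
is an integer $q$ with
\[
 |\varrho\,\B(x',t')-q\al(m)t'^m|\le\al(m)t'^m/4
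 \quad\text{whenever $\B(x',t')\subset\B(x,t)$, $t'\ge t/4$}.
\]}%
Otherwise, after rescaling, there is a sequence on $\U(0,2)$ with $\varrho$
bounded and $\Sigma$, $\xi$, $\varrho-N\Lm^m$ tending to $0$ in mass. Then
$\varrho\to c\Lm^m$ for a constant $c$, and it suffices to show that $c$ is an
integer. For a cutoff function $\zeta$ equal to $1$ on $\B(0,1)$,
\[
 \Delta(\zeta\varrho)=\Div\Div(\zeta\Sigma)
 +\Div(\zeta\xi+\varrho\nabla\zeta-\Sigma\nabla\zeta).
\]
So $\zeta\varrho$ is the sum of a Calder\'on Zygmund transform of $\zeta\Sigma$
and a sequence which is precompact in $\mathbf L_1^{\mathrm{loc}}$. The first
summand tends to $0$ as a distribution. By the weak type $(1,1)$ estimate,
applied after mollification, the density of its absolutely continuous part
tends to $0$ in measure. Hence $N\to c$ in measure on $\B(0,1)$, and the
assertion follows.

For $t=s$ the assertion yields one bounded integer $q$ for all $|x|\le R-10s$,
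by connectedness. With $\Lambda'$ large it can be iterated along $t=2^{-i}s$,
with the same $q$, until $\omega'\,\B(x,2t)>\gamma t^m$ holds for the first time.
At that radius one still has $\varrho\,\B(x,2t)\lesssim t^m$. Besicovitch's
theorem thus bounds the integral of $|N-q|$ over the set of such $x$ by a
multiple of $b/\gamma$. At almost all other $x$ the density of $\varrho$ is
within $1/4$ of both $q$ and $N(x)$, so $N(x)=q$.
\end{proof}

\begin{remark}
This is a projected form of Almgren's Lipschitz approximation \cite{Alm00},
and the middle paragraph is Allard's strong constancy lemma \cite{All86}. For
stationary varifolds, a related estimate is \cite[Lemma 2.5]{OAI26a}.
\end{remark}

\section{Typical points}\label{sec:typical}
This section isolates the singular part of $\delta W$ and describes the
blow-ups at its typical points.

\begin{miniremark}\label{hyp}
Until the end of Section \ref{sec:covering}, $V$ and $W$ are as in the
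structure theorem, $2\le m<n$, and $\psi=|h|^2\|V\|$. All statements are local,
so the measures involved are taken to be finite and are extended by zero to
$\R^n$. Write $\Theta(y)=\dens^m(\|V\|,y)$ and
\begin{gather*}
 \vartheta(y,r)=\frac{\|V\|\,\B(y,r)}{\al(m)r^m},\qquad
 H(y,r)=\int_{\B(y,r)}|z-y|^{2-m}\ud\psi z,\\
 D(y,r)=\int_{\B(y,r)}\frac{|S^\perp(z-y)|^2}{|z-y|^{m+2}}\ud\|V\|z,\qquad
 d(y,r)=\int_{\B(y,r)}\frac{|S^\perp(z-y)|^2}{r^{m+2}}\ud\|V\|z .
\end{gather*}
Then $\int_0^rd(y,s)s^{-1}\ud s\le D(y,r)$. Since $h$ is orthogonal to $S$, the
monotonicity identity \cite[4.5]{Men16} and Young's inequality give
\begin{equation}\label{eq:mono}
 D(y,r)\le2\al(m)(\vartheta(y,r)-\Theta(y))+H(y,r)
\end{equation}
whenever $\Theta(y)$ exists and is finite.
\end{miniremark}

\begin{lemma}\label{lem:typical}
One has $\delta W=-h\|W\|+\nu\mu$, where $\mu$ is a Radon measure singular to
$\|V\|$ and $|\nu|=1$. For $\mu$ almost all $y$,
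\[
 1\le\Theta(y)<\infty,\quad\limsup_{r\to0+}r^{-k}\mu\,\B(y,r)<\infty,\quad
 \lim_{r\to0+}(D+H)(y,r)=0.
\]
\end{lemma}
\begin{proof}
By \ref{q:menne}, $\mathbf h(W,\cdot)=h$ holds $\|W\|$ almost everywhere. This
gives the formula with $\mu$ singular to $\|W\|$. At $\mu$ almost every $y$ the
integrals of $|\nu-\nu(y)|\mu$ and $|h|\|W\|$ over $\B(y,r)$ are
$o(\mu\,\B(y,r))$. Testing $\delta W$ with $\sup\{r-|z-y|,0\}\nu(y)$ then yields
\begin{equation}\label{eq:tent}
 \mu\,\B(y,r/2)\lesssim r^{-1}\|W\|\,\B(y,r)\quad\text{for small $r$}.
\end{equation}
If $\mu$ were not singular to $\|V\|$, there would be such a $y$ with
$0<\dens^m(\mu,y)<\infty$ and $\dens^m(\|W\|,y)=0$. Applying \ref{lem:stray}
with $\rho=r$ and $\Lambda r$ arbitrarily large would give
$\|W\|\,\B(y,r)=o(r^{m+1})$, contrary to \eqref{eq:tent}.

Consequently $\psi\,\B(y,r)=o(\mu\,\B(y,r))$ at $\mu$ almost all $y$. By
\eqref{eq:tent} and H\"older's inequality,
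$\|\delta V\|\,\B(y,r)\lesssim r^{-1/2}\|V\|\,\B(y,2r)$ for small $r$. Hence the
monotonicity identity gives
\[
 \vartheta(y,s)\le\vartheta(y,r)+\Gamma\textstyle\int_s^r
 t^{-1/2}\vartheta(y,2t)\ud t\quad\text{for $s<r$}.
\]
By absorption $\vartheta(y,\cdot)$ is bounded, and then it has a limit at $0$.
Now \eqref{eq:tent} gives $(\mu+\psi)\,\B(y,r)=O(r^k)$. So $H(y,r)$ is finite,
and so is $D(y,r)$ by \eqref{eq:mono}. Tangent varifolds at $y$ are stationary
integral cones, so $\Theta(y)\ge1$ or $\Theta(y)=0$. In the latter case
\ref{lem:stray} and \eqref{eq:tent} imply
$\mu\,\B(y,r/2)\lesssim r\,\mu\,\B(y,2r)$. Then $\dens^n(\mu,y)=0$, which happens
only on a $\mu$ null set.
\end{proof}

\begin{definition}\label{def:adm}
A compact subset $K$ of $U$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item $\Theta$ and $\nu$ are continuous on $K$, and $\Theta\ge1$. Either
$\Theta|K$ is a constant integer or it takes no integer value.
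\item Uniformly for $y\in K$ as $r\to0+$, one has
$\vartheta(y,r)\to\Theta(y)$, $(D+H)(y,r)\to0$, $\mu\,\B(y,r)=O(r^k)$, and
\[
 (\|V\|+\psi)\,\B(y,r)+\textstyle\int_{\B(y,r)}|\nu-\nu(y)|\ud\mu
 =o(\mu\,\B(y,r)).
\]
\end{enumerate}
It is \emph{diffuse} if in addition $\mu\,\B(y,r)=o(r^k)$ uniformly for
$y\in K$.
\end{definition}

By the theorems of Lusin and Egorov, countably many admissible sets cover
$\mu$ almost all of $U$. Likewise, countably many diffuse sets cover $\mu$
almost all of $\{y:\dens^k(\mu,y)=0\}$.

\begin{miniremark}\label{units}
To pass to the \emph{units of $(y,r)$} means to replace $V$, $W$, $K$ by their
images under $z\mapsto(z-y)/r$, and $\mu$, $\psi$ by $r^{-k}$, respectively
$r^{2-m}$, times their images. The new $\mu$ is also written $\mu_{y,r}$. The
quantities in \ref{hyp} are invariant under this change. If $y\in K$ and
$r\to0$, then in these units, uniformly for $z\in K$ and bounded $t$,
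\begin{equation}\label{eq:small}
 (r\|V\|+r^{-1}\psi)\,\B(z,t)+\textstyle\int_{\B(z,t)}|\nu-\nu(z)|\ud\mu
 =o(\mu\,\B(z,t)).
\end{equation}
Note that $|h|\|V\|\le r\|V\|+r^{-1}\psi$.
\end{miniremark}

The \emph{spine} of a stationary cone $C$ is the subspace of all $x$ with
$S^\perp x=0$ for $C$ almost all $(z,S)$. The cone is invariant under
translations along its spine, as one sees by testing $\delta C$ with
$\varphi x$.

\begin{lemma}\label{lem:limits}
Suppose $K$ is admissible, $y_j\in K$, $y_j\to y$, $r_j\to0+$, and the units of
$(y_j,r_j)$ are used.

Then, along a subsequence, $V\to C$, $W\to Z$, $\mu\to\mu_\infty$, and the
following statements hold.
\begin{enumerate}
\item $C$ is a stationary integral cone of density $\Theta(y)$, $Z\le C$ is
integral, and $\delta Z=\nu(y)\mu_\infty$. Every limit of points of $K$ lies
in the spine of $C$.
\item If $\mu\res K$ has a nonzero limit, then $C$ is a book or planar.
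\item If $C=\sum_iq_i\var(L,u_i)$ with distinct $u_i$ and
$\spt\mu_\infty\subset L$, then $Z=\sum_ip_i\var(L,u_i)$ with integers
$0\le p_i\le q_i$, and $\nu(y)\mu_\infty=-(\sum_ip_iu_i)\Hm^k\res L$.
\item If $C$ is planar, then $\mu_\infty$ is a finite sum of measures
$\Hm^k\res L_i$ with parallel affine $k$ planes $L_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Convergence and the first sentence of (1) follow from Allard's compactness
theorem and \ref{def:adm}. If $x$ is a limit of points of $K$, then
$S^\perp(z-x)=0=S^\perp z$ for $C$ almost all $(z,S)$, since $D\to0$ uniformly
on $K$.

The limit of $\mu\res K$ is supported in the spine and gives measure $O(t^k)$
to balls of radius $t$. So in (2) the spine has dimension at least $k$, and
$C$ is the product of a $k$ plane with a one dimensional integral cone.
Statement (3) is the constancy theorem on each half-plane. In (4) the
multiplicity of $Z$ is a bounded integer valued function on the plane with
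distributional gradient $-\nu(y)\mu_\infty$. It is therefore a monotone
function of $\nu(y)\bullet z$.
\end{proof}

\section{Points of positive density}\label{sec:positive}
The main point of this section is that a nonplanar book which carries boundary
measure persists at all smaller scales on a set of positive measure.

\begin{lemma}\label{lem:drift}
Suppose $K$ is admissible, $F\subset K$ is compact, $y_0$ is a point of $\mu$
density one of $F$, $r_j\to0+$, $V_{y_0,r_j}\to C$,
$\mu_{y_0,r_j}\to\mu_\infty\ne0$, and $C$ is not planar.

Then for every sufficiently small $\alpha>0$ there is a $\mu$ measurable
$F'\subset F$ with $\mu(F')>0$ which lies in a $k$ dimensional Lipschitz graph
and at whose points all tangent varifolds $C'$ of $V$ satisfy
$\mathbf d(C',C)\le\alpha$.
\end{lemma}
\begin{proof}
Use the units of $(y_0,r_j)$ and put $\sigma=\mu\res F$. By \ref{lem:limits},
$C=\sum_iq_i\var(L,u_i)$ with distinct $u_i$, and $\sigma\to c\,\Hm^k\res L$ with
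$c>0$. Choose a smooth map $\mathbf u:L^\perp\setminus\{0\}\to L^\perp$,
homogeneous of degree $0$, which equals $u_i$ on an open cone around $u_i$ for
each $i$. Let $\mathscr B$ be the compact set of stationary books $C'$ with
$\mathbf d(C',C)\le\alpha$.

For small $\alpha$ each $C'\in\mathscr B$ is nonplanar, and its spine is the
graph of a linear map $A:L\to L^\perp$ with $|A|\le1/8$. Its pages have the form
$\{x+Ax+\rho u':x\in L,\ \rho>0\}$, where the unit vectors $u'\in L^\perp$ lie in
the chosen cones. The multiplicities $q'$ of the pages in the cone around
$u_i$ add up to $q_i$. Put
\[
 \operatorname{dev}C'=\textstyle\sum q'|u'-\mathbf u(u')|^2 .
\]
If $\operatorname{dev}C'+|A|=0$, then $C'=C$. Hence this sum is bounded away
from $0$ on $\{C'\in\mathscr B:\mathbf d(C',C)\ge\alpha/2\}$.

\step1{Stopping.}
Fix $\delta>0$, small compared with $c$. For $y\in F\cap\B(0,20)$ let $t(y)$ be
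the infimum of all $t\le1$ such that
\[
 \mathbf d(V_{y,s},C)<\alpha\quad\text{and}\quad
 \sigma\,\B(y,6s)>\delta s^k\qquad\text{for $t\le s\le1$}.
\]
Then $\sup t\to0$ as $j\to\infty$. By \ref{lem:limits}, along any sequence of
such points $y$ and bounded positive scales $s\ge t(y)$, every limit of
$V_{y,s}$ lies in $\mathscr B$, and limits of points of $(F-y)/s$ lie in its
spine. In particular, for large $j$,
\begin{equation}\label{eq:cone}
 |L^\perp(y-y')|\le|y-y'|/4\quad
 \text{if $y,y'\in F\cap\B(0,20)$, $|y-y'|\ge t(y)$}.
\end{equation}
If $\sigma\{t=0\}>0$ for some large $j$, take $F'=\{t=0\}$. Assume that this
never happens.

The $5r$ lemma gives finitely many disjoint balls $\B(y_i,t_i)$ with
$t_i=t(y_i)$ whose fivefold enlargements cover $F\cap\B(0,20)$ up to $\sigma$
measure $o(1)$. By \eqref{eq:cone} the discs $L\cap\B(Ly_i,3t_i/4)$ are
disjoint, so $\sum t_i^k\lesssim1$. For each $i$, either
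$\sigma\,\B(y_i,5t_i)\le\delta t_i^k$ or $\mathbf d(V_{y_i,t_i},C)=\alpha$. Let $I$
be the set of indices of the second kind with $|y_i|\le2$. Since $\delta$ is
small and $\sigma\,\B(y_i,5t_i)\lesssim t_i^k$,
\begin{equation}\label{eq:many}
 \liminf_{j\to\infty}\textstyle\sum_{i\in I}t_i^k>0.
\end{equation}
The remaining steps contradict this.

\step2{An approximating graph.}
For $x\in L$ put $\tau(x)=\min_i(|x-Ly_i|+t_i)$. This positive function has
Lipschitz constant at most $1$ and tends to $0$ uniformly on $\B(0,10)$. It is
comparable to $t_i$ on $\B(Ly_i,t_i/2)$. Take a Whitney partition of unity
$\varphi_p$ on $L\cap\B(0,9)$ with $\spt\varphi_p\subset\B(x_p,\tau(x_p)/4)$,
bounded overlap, $\int\varphi_p\gtrsim\tau(x_p)^k$, and
$|D^l\varphi_p|\lesssim\tau(x_p)^{-l}$.

Let $i(p)$ realise the minimum at $x_p$. Let $C_p\in\mathscr B$ be nearest to
$V_{y_{i(p)},\tau(x_p)}$, and let $A_p$ be the slope of its spine. Define
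\begin{gather*}
 \ell(x)=\textstyle\sum_p\varphi_p(x)
 \big(L^\perp y_{i(p)}+A_p(x-Ly_{i(p)})\big),\\
 \xi(x)=x+\ell(x),\qquad\tilde\tau=\textstyle\sum_p\tau(x_p)\varphi_p .
\end{gather*}
Consider any sequence of points $x\in L\cap\B(0,8)$, and rescale by $\tau(x)$.
By \eqref{eq:cone}, the points $y_{i(p)}$ belonging to nearby $p$ stay at
bounded distance from each other. So they converge to points of the spine of
one book, which is the limit of all these $C_p$. Hence the rescaled $\ell$
converges in $C^2$ near $x$ to the function whose graph is that spine. This
proves, uniformly on $L\cap\B(0,8)$,
\[
 |\ell|+\tau|D^2\ell|\to0,\qquad
 |D\ell-A_p|\to0\ \text{on $\spt\varphi_p$},\qquad|D\ell|\le1/4.
\]
It also shows that every limit of $V_{\xi(x),s}$ with bounded $s\ge\tau(x)$
lies in $\mathscr B$. Finally, $\mathbf d(C_p,C)\to\alpha$ if $\spt\varphi_p$
meets $\B(Ly_i,t_i/2)$ for some $i\in I$.

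\step3{One has $\int_{L\cap\B(0,5)}|D\ell|^2\ud\Hm^k\to0$.}
As the limits just mentioned are cones, $d(\xi(x),s)\to0$ uniformly for
$\tau(x)\le s\le6$. If $i$ realises $\tau(x)$, then
$|\xi(x)-y_i|\lesssim\tau(x)$, so
$d(\xi(x),s)\lesssim d(y_i,2s)+(\tau(x)/s)^2$ when $s/\tau(x)$ is large.
Splitting the range of $s$ at a large multiple of $\tau(x)$ gives
\begin{equation}\label{eq:dini}
 \textstyle\int_{\tau(x)}^6d(\xi(x),s)s^{-1}\ud s\to0
 \quad\text{uniformly for $x\in L\cap\B(0,8)$}.
\end{equation}
For $x,v\in L$ with $|x|\le7$, $|v|\le1$, let
\[
 \Delta=\ell(x+v)+\ell(x-v)-2\ell(x)=\xi(x+v)+\xi(x-v)-2\xi(x)\in L^\perp.
\]
If $|v|\le\tau(x)/2$, then $|\Delta|\le o(1)|v|^2/\tau(x)$. Otherwise
$V_{\xi(x),2|v|}$ is close to $\mathscr B$. The spines of the members of
$\mathscr B$ meet $L^\perp$ only in $0$, so
\[
 |\Delta|^2\lesssim|v|^{-m}\int_{\B(\xi(x),2|v|)}|S^\perp\Delta|^2\ud\|V\|
 \lesssim|v|^2\sum_{x'\in\{x,x\pm v\}}d(\xi(x'),6|v|),
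\]
and here $\tau(x')\le3|v|$. With \eqref{eq:dini} it follows that
$\iint|\Delta|^2|v|^{-k-2}\ud v\ud x\to0$.

By Plancherel's theorem, the same double integral over $L\times L$, formed for
a compactly supported function, is a constant multiple of the Dirichlet
integral of that function. Apply this to $\ell$ times a fixed cutoff function
supported in $\B(0,6)$. The additional terms tend to $0$, because $\ell\to0$
uniformly and $|D\ell|\le1/4$.

\step4{The flux of the pages.}
Let $w(z)=L^\perp z-\ell(Lz)$. Choose $\chi$ with $\chi=1$ on $[0,1]$ and
$\chi=0$ on $[2,\infty)$. Choose $\varphi\ge0$ on $L$, supported in $\B(0,4)$
and equal to $1$ on $\B(0,3)$. Test $\delta V$ with
\[
 \varphi(Lz)\,\chi(|w|)\,\big(1-\chi(|w|/\tilde\tau(Lz))\big)\,\mathbf u(w).
\]
The result tends to $0$, since $\|\delta V\|\to0$. There are three kinds of
terms.

The derivative of $\mathbf u(w)$ is $O(1/|w|)$ and vanishes if $w$ lies in one
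of the chosen cones. Consider the points $z$ at which it contributes and
$s\le|w|\le2s$. By Step 2 they stay a distance of order $s$ away from the
support of the book approximating $V$ near $\xi(Lz)$ at scale $s$. By
\ref{lem:stray} with $\Lambda=1/s$, their $\|V\|$ measure is at most of order
$s^2\psi\,\B(0,10)$. Summing over dyadic $s$ shows that this term tends to $0$.

The terms with derivatives of $\varphi(Lz)$ and $\chi(|w|)$ converge to
$-q\int\varphi$, where $q=\sum q_i$. Indeed, $S\mathbf u=\mathbf u\in L^\perp$
holds $C$ almost everywhere, so the contributions of $\nabla\varphi$ and $D\ell$
disappear in the limit.

Multiply the remaining term by $\varphi_p(Lz)$ and rescale by $\tau(x_p)$. On a
page $\{x+Ax+\rho u'\}$ one has $w=\rho u'$ in the limit. Its Jacobian is
$1+O(|A|)$, and
\[
 \mathbf u(w)\bullet S\nabla(|w|/\tilde\tau)
 =\big(\mathbf u(u')\bullet u'+O(|A|)\big)/\tilde\tau
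 \quad\text{for $\tilde\tau\le\rho\le2\tilde\tau$}.
\]
Integrating in $\rho$ shows that the $p$-th part equals
\[
 \big(q-\tfrac12\operatorname{dev}C_p+O(|A_p|)\big)
 \textstyle\int\varphi\varphi_p+o(\tau(x_p)^k),
\]
uniformly in $p$. By Step 3, $\sum_p|A_p|\int\varphi\varphi_p\to0$. Adding the
three kinds of terms gives
\[
 \textstyle\sum_p(\operatorname{dev}C_p+|A_p|)\int\varphi\varphi_p\to0 .
\]
The summands in brackets are bounded away from $0$ whenever $\spt\varphi_p$
meets one of the disjoint discs $L\cap\B(Ly_i,t_i/2)$ with $i\in I$. This
contradicts \eqref{eq:many}.
\end{proof}

\begin{remark}
Steps 1--3 are modelled on the construction of Lipschitz graphs by David and
Semmes \cite{DS91}. The identity used at the end of Step 3 is the elementary
case of Dorronsoro's theorem \cite{Dor85}.
\end{remark}

\begin{theorem}\label{thm:positive}
Suppose $K$ is admissible and $K_+=K\cap\{y:\dens^{*k}(\mu,y)>0\}$.

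Then $\mu\res K_+$ is $k$ rectifiable. At $\mu$ almost every $y\in K_+$, either
$V$ has a unique tangent varifold, or $C$ is planar for each limit
$(C,\mu_\infty)$ of $(V_{y,r},\mu_{y,r})$ with $\mu_\infty\ne0$.
\end{theorem}
\begin{proof}
Let $K'$ be the Borel set of points of $K$ having a limit with $C$ nonplanar
and $\mu_\infty\ne0$. Lemma \ref{lem:drift} applies to every compact subset of
$K'$ of positive measure, with arbitrarily small $\alpha$. By exhaustion,
$\mu$ almost all of $K'$ is covered by countably many Lipschitz graphs, and
the tangent varifold is unique $\mu$ almost everywhere on $K'$. Moreover
$\mu\res K$ is absolutely continuous with respect to $\Hm^k$.

Now let $y\in K\setminus K'$ and $f(r)=\mu\,\B(y,r)/(\al(k)r^k)$. By
\ref{lem:limits}\,(4), as $r\to0$ the functions $\rho\mapsto f(r\rho)$
subconverge, locally uniformly for $\rho>0$, to finite sums
\[
 g(\rho)=\textstyle\sum_i\sup\{1-d_i^2/\rho^2,0\}^{k/2}.
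\]
Such a function is nondecreasing, and $g(\rho)>g(1)$ for $\rho>1$ unless $g(1)$
is an integer.

Suppose $f$ had no limit at $0$. Choose $c<c'$ between its lower and upper
limit, with $c'$ not an integer, and $r_j\to0$ with $f(r_j)<c$. Put
$s_j=\sup\{s<r_j:f(s)\ge c'\}$. A limit $g$ along $s_j$ satisfies $g(1)=c'$.
Since $g$ is nondecreasing, $r_j/s_j\to\infty$. So $g\le c'$ on $[1,\infty)$,
which is impossible. Thus the density of $\mu$ exists on $K\setminus K'$, and
\ref{q:preiss} applies.
\end{proof}

\section{Excess estimates}\label{sec:excess}
This section provides a packing estimate, a lower bound for the excess in
terms of $\mu$, and a bound for the growth of the excess at smaller scales.

\begin{definition}\label{def:excess}
For $P\in\G(n,m)$ and a map $f:P\to P^\perp$, let $g(z)=P^\perp z-f(Pz)$. In the
units of $(y,r)$ put
\[
 [g]^2=\textstyle\int_{\B(0,1)}|g|^2+|Dg\,S|^2\ud\|V\|
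\]
and define
\begin{gather*}
 E_0(y,r)^2=\inf_P\textstyle\int_{\B(0,1)}|P^\perp S|^2\ud\|V\|,\qquad
 E_1(y,r)=\displaystyle\inf_P\,[P^\perp],\\
 E_2(y,r)=\inf_{P,f}\big([g]+|D^2f|^{3/2}\big),
\end{gather*}
where $f$ ranges over the harmonic homogeneous quadratic maps. In the original
units let
\[
 \Phi(y,r)=r^k\big(E_1(y,r)E_2(y,r)\big)^{1/2}.
\]
\end{definition}

On an admissible set, and for small $r$, these excesses are bounded. Using
$|P^\perp z|\le|P^\perp Sz|+|S^\perp z|$, one finds
\begin{equation}\label{eq:compare}
 E_2\le E_1\lesssim E_2^{2/3},\qquad E_1^2\lesssim E_0^2+D .
\end{equation}
If $f$ is any harmonic map with $C^2$ norm at most $\kappa\le1$, then
$\Delta_Sg=\trace(D^2g\,S)$ equals $D^2f\bullet PS^\perp P$, so
\begin{equation}\label{eq:lap}
 |\Delta_Sg|\lesssim\kappa|P^\perp S|^2,\qquad
 |P^\perp S|\lesssim|Dg\,S|+\kappa .
\end{equation}

\begin{lemma}\label{lem:packing}
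There exists $\delta_0>0$ with the following property.

Suppose $K$ is admissible, $\rho$ is small, $F\subset K\cap\B(x,\rho)$,
$\tau>0$, and $D(y,\rho)\le\delta_0\tau^2$ for $y\in F$. Then $F$ is covered by a
set of finite $\Hm^k$ measure and countably many balls $\B(y_i,r_i/32)$ with
$y_i\in F$, $r_i\le\rho$, and $\sum_i\Phi(y_i,r_i)\lesssim\tau\rho^k$.
\end{lemma}
\begin{proof}
\emph{Suppose $\B(y_i,s_i)$ are finitely many disjoint balls with $y_i\in F$,
$s_i\le\rho$, and $E_0(y_i,s)>\tau$ for $320s_i\le s\le\rho$. Then
$\sum s_i^k\lesssim\rho^k$.}

To see this, one may assume by subdividing that the centres lie in a ball of
radius $10^{-4}\rho$. Let $\sigma$ and $\beta$ be as in \ref{q:reif}, and let $M$
be the supremum of $r^{-k}\sigma\,\B(x',r)$ over the balls containing at least
two centres. It is finite, and only radii $r\le10^{-4}\rho$ matter.

Let $y$ be a centre and $\beta(y,s)\ne0$ with $640s\le\rho$. Then $\B(y,s)$
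contains another centre, so $E_0(y,320s)>\tau$. Let
$\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of the second moment of
$\sigma\res\B(y,s)$ about its barycentre, and let $P$ be spanned by the first
$m$ eigenvectors. For all $(z,S)$,
\[
 \lambda_m|S^\perp P|^2\le\textstyle\int_{\B(y,s)}|S^\perp(z-y')|^2\ud\sigma y'.
\]
Integrate over $z\in\B(y,320s)$ and use $s^{k+2}\beta(y,s)^2\le n\lambda_m$. This
gives
\[
 \beta(y,s)^2\lesssim\tau^{-2}s^{-k}
 \textstyle\int_{\B(y,s)}d(y',640s)\ud\sigma y'.
\]
By Fubini's theorem,
\[
 \textstyle\int_{\B(x',r)}\int_0^r\beta(y,s)^2s^{-1}\ud s\ud\sigma y
 \lesssim\delta_0M^2r^k\quad\text{for $640r\le\rho$}.
\]
If $\B(x',r)$ contains two centres, all balls centred in it lie in $\B(x',3r)$.
Applying \ref{q:reif} to these balls yields $M\lesssim1+\delta_0^{1/2}M$. For
small $\delta_0$ this proves the assertion.

It follows that the set of $y\in F$ with $E_0(y,s)>\tau$ for all $s\le\rho$ has
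finite $\Hm^k$ measure. For each other $y\in F$ choose $r(y)\le\rho$ with
$E_0(y,r(y))\le\tau$ and $E_0(y,s)>\tau$ for $2r(y)\le s\le\rho$. Apply the $5r$
lemma to the balls $\B(y,r(y)/160)$. By \eqref{eq:compare},
$\Phi(y,r(y))\lesssim\tau\,r(y)^k$.
\end{proof}

\begin{remark}
The estimate for $\beta$ is the best approximation argument of Naber and
Valtorta \cite{NV17,NV20}, with the dependence on the tilt kept explicit. For
a similar use in a problem where the slope may degenerate, see \cite{AKN22}.
\end{remark}

\begin{lemma}\label{lem:flux}
Suppose $K$ is diffuse.

Then $\mu\,\B(y,r/2)\lesssim r^kE_2(y,r)$ for $y\in K$ and small $r$.
\end{lemma}
\begin{proof}
Otherwise there are $y_j\in K$ and $r_j\to0$ in whose units one can choose $P$
and $f$ with
\[
 a=[g]+|D^2f|^{3/2}=o(\mu\,\B(0,1/2)).
\]
Since $K$ is diffuse, $\mu\,\B(0,1)\to0$. Put $\nu_0=\nu(y_j)$ and
\[
 \varsigma=\textstyle\int_{\B(0,1)}|P^\perp z|^2+|P^\perp S|^2\ud\|V\|
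 \lesssim a^{4/3}.
\]

First test $\delta W$ with $\varphi\nabla(\nu_0\bullet g)$, where
$\varphi=\sup\{1-|z|^2,0\}^2$. By \eqref{eq:lap} the result is $O(a)$. The
superlevel sets of $\varphi$ are balls, so by \eqref{eq:small} the result also
equals $(|P^\perp\nu_0|^2+o(1))\int\varphi\ud\mu$. Hence $P^\perp\nu_0\to0$.

Let $c=1/(16m)$. There is $\rho\in[1/2,3/4]$ such that
\[
 e=\mu\,\B(0,\rho)\quad\text{satisfies}\quad\mu\,\B(0,\rho+e^c)\le2e .
\]
Indeed, start at $1/2$ and replace $\rho$ by $\rho+e^c$ as long as this fails.
The increments grow geometrically and are $o(1)$, so the process stops before
$3/4$. Put $l=e^c$ and $s=l^2$. By \eqref{eq:small},
$\|\delta W\|\,\B(0,\rho+l)\lesssim e$, and also $\varsigma\lesssim e^{4/3}$. So
\ref{lem:proj} applies to $W$ in $\U(0,\rho+l)$, with $\omega=s\|\delta W\|$ and
\[
 b\lesssim se+\varsigma s^{-2}=o(s^{m+1}).
\]

Now test $\delta W$ with $\zeta(|z|^2)P\nu_0$, where $\zeta(|z|^2)$ equals $1$ on
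$\B(0,\rho)$, vanishes outside $\B(0,\rho+l/2)$, lies between $0$ and $1$, and
$|\zeta'|\lesssim l^{-1}$, $|\zeta''|\lesssim l^{-2}$. By \eqref{eq:small} the
result is at least $e/2$. On the other hand,
\[
 \Div_S(\zeta(|z|^2)P\nu_0)=2J\zeta'(|Pz|^2)\,\nu_0\bullet Pz
 +O\big(l^{-2}(|P^\perp z|^2+|P^\perp S|^2)\big).
\]
The function $2\zeta'(|x|^2)\nu_0\bullet x$ has integral $0$ over $P$. Therefore
\[
 e\lesssim b/l+\varsigma/l^2\lesssim le+e^{4/3-5c}=o(e),
\]
a contradiction.
\end{proof}

\begin{remark}\label{rem:flux}
The choice of $\rho$ is Borel's growth lemma. By \ref{lem:flux} and
\eqref{eq:small}, in the units of $(y,r)$ with $y\in K$ and $r\to0$,
\begin{equation}\label{eq:negl}
 r=o(E_2(0,1)),\qquad\psi\,\B(0,1/2)=o(E_2(0,1)^2).
\end{equation}
\end{remark}

\begin{lemma}\label{lem:growth}
Suppose $K$ is diffuse.

Then, uniformly for $y\in K$ and $x\in K\cap\B(y,r/32)$ as $r\to0+$,
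\[
 H(x,r/4)=o(E_1(y,r)^2),\qquad
 E_1(x,t)\lesssim(r/t)^{1/8}E_1(y,r)\quad\text{for $0<t\le r/2$}.
\]
\end{lemma}
\begin{proof}
Use the units of $(y,r)$ and put $\varepsilon=E_1(0,1)$. It is enough to
consider sequences with $\varepsilon\to0$. After a rotation, a fixed plane $P$
realises $\varepsilon$. Then $V\to Q\var(P)$, and $\Theta=Q$ on $K$ by
\ref{def:adm}\,(1).

Apply \ref{lem:proj} to $V$ in $\U(0,1/2)$ with fixed $s$ and $\omega=s\psi$.
Together with \eqref{eq:jac} and \eqref{eq:negl} this gives
$\vartheta(x,1/4)-Q\lesssim\varepsilon^2$. Put $M^2=\varepsilon^2+H(x,1/4)$. Then
$D(x,1/4)\lesssim M^2$ by \eqref{eq:mono}. Integrating
\[
 |P^\perp x|\le|P^\perp z|+|P^\perp S(z-x)|+|S^\perp(z-x)|
\]
over $z\in\B(x,1/4)$ gives $|P^\perp x|\lesssim M$.

Translate $x$ to $0$ and put $p(z)=|P^\perp z|^2/|z|^2$. Let $\zeta(t)=t^{1/4}$ for
$t\le1/8$ and $\zeta(t)=0$ for $t\ge1/4$, with $\zeta\ge0$ smooth for $t>0$.
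Since $\nabla p\bullet z=0$,
\begin{multline*}
 \Div_S\big(\zeta(|z|)|z|^{-m}p\,z\big)
 =p\,\zeta'|z|^{-m-1}|Sz|^2+mp\,\zeta|z|^{-m-2}|S^\perp z|^2\\
 -\zeta|z|^{-m}\nabla p\bullet S^\perp z .
\end{multline*}
This field is a legitimate test field, because the mass ratios are bounded.
Use $|\nabla p|\le2p^{1/2}/|z|$ and $|h\bullet z|\le|h||S^\perp z|$. For the finite
number $I=\int_{\B(0,1/8)}p|z|^{1/4-m}\ud\|V\|$ one obtains
$I\lesssim M^2+I^{1/2}M$, hence $I\lesssim M^2$.

Testing $\delta V$ with $\varphi^2P^\perp z$, for a cutoff function $\varphi$, gives
the usual inequality
\[
 \textstyle\int_{\B(0,t)}|P^\perp S|^2\ud\|V\|\lesssim
 t^{-2}\int_{\B(0,2t)}|P^\perp z|^2\ud\|V\|+t^2\psi\,\B(0,2t).
\]
Consequently $E_1(x,t)\lesssim t^{-1/8}M$ for $t\le1/2$. Finally,
\eqref{eq:small}, \eqref{eq:negl} and \ref{lem:flux} yield
\begin{align*}
 H(x,1/4)&\lesssim\psi\,\B(x,1/4)
 +\textstyle\int_0^{1/4}t^{1-m}\psi\,\B(x,t)\ud t\\
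 &\le o(\varepsilon^2)+o(r)\textstyle\int_0^{1/4}E_1(x,2t)\ud t=o(M^2).
\end{align*}
Thus $M\lesssim\varepsilon$, and both assertions follow.
\end{proof}

\begin{remark}
The bound for $I$ follows Simon \cite{Sim93} and goes back to Hardt and Simon
\cite{HS79}.
\end{remark}

\section{Linearisation}\label{sec:linear}
Here the spread of the sheets of a nearly flat varifold is shown to converge
to a subharmonic function. Then the zeros of such functions are studied.

\begin{lemma}\label{lem:blowup}
Suppose $O=\U(0,1/2)$, $V_j\in\IV_m(O)$, $\delta V_j=-h_j\|V_j\|$,
$V_j\to Q\var(P)$ with $Q\ge1$, $0<a_j\to0$, $f_j:P\to P^\perp$ are harmonic with
$C^2$ norms $O(a_j^{2/3})$ on $P\cap O$, $g_j=P^\perp-f_j\circ P$, and
\[
 \textstyle\int|g_j|^2+|Dg_j\,S|^2\ud\|V_j\|=O(a_j^2),\qquad
 \int|h_j|^2\ud\|V_j\|=o(a_j^2).
\]

Then, along a subsequence, there are a harmonic map $u$ and a nonnegative
subharmonic function $v$ on $P\cap O$ such that, with
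$\hat g_j=g_j-a_ju\circ P$ and $\lambda=\Delta v$,
\begin{gather*}
 a_j^{-1}\hat g_j\|V_j\|\to0,\qquad a_j^{-1}D\hat g_j\,S\|V_j\|\to0,\\
 a_j^{-2}|\hat g_j|^2\|V_j\|\to v^2\Hm^m\res P,\qquad
 a_j^{-2}|D\hat g_j\,S|^2\|V_j\|\to\tfrac12\Delta(v^2)
\end{gather*}
as measures on $O$. For compact $A\subset O$ and $c>0$,
\begin{equation}\label{eq:defect}
 \limsup_{j\to\infty}a_j^{-2}\int_{A\cap\{|P^\perp S|>c\}}|P^\perp S|^2\ud\|V_j\|
 \le4\int_Av\ud\lambda .
\end{equation}
\end{lemma}
\begin{proof}
By \ref{rem:stray}, compact subsets of $O\setminus P$ have $\|V_j\|$ measure
$o(a_j^2)$. So all limit measures are supported in $P$. Moreover, functions
$\varphi(Pz)$ may be used as test functions, since a cutoff in $P^\perp z$
produces errors $o(a_j^2)$. For scalar $F$ and $e\in P$, test $\delta V_j$ with
$\varphi\nabla F$ and with $F\varphi e$:
\begin{gather}
 \textstyle\int\nabla\varphi\bullet S\nabla F+\varphi\Delta_SF
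 +\varphi h_j\bullet\nabla F\ud\|V_j\|=o(a_j^2),\label{eq:vert}\\
 \textstyle\int\varphi\,e\bullet S\nabla F+F\,e\bullet S\nabla\varphi
 +F\varphi h_j\bullet e\ud\|V_j\|=o(a_j^2).\label{eq:hor}
\end{gather}
Here $e\bullet S\nabla\varphi=\partial_e\varphi+O(|P^\perp S|^2)$, and
$\int|P^\perp S|^2\ud\|V_j\|=O(a_j^{4/3})$.

Let $Qu$ be the limit of $a_j^{-1}g_j\|V_j\|$, and take for $F$ the components of
$g_j$. By \eqref{eq:hor}, $a_j^{-1}Dg_j\,S\|V_j\|\to Q\,Du\circ P$. By
\eqref{eq:vert} and \eqref{eq:lap}, $u$ is harmonic. This gives the first two
limits. Locally, $\hat g_j$ satisfies the same hypotheses as $g_j$.

Let $w$ and $\epsilon$ be the limits of $a_j^{-2}|\hat g_j|^2\|V_j\|$ and
$a_j^{-2}|D\hat g_j\,S|^2\|V_j\|$. Take $F=|\hat g_j|^2/2$. By \eqref{eq:lap},
locally,
\[
 \textstyle\int|\hat g_j||\Delta_S\hat g_j|+|\hat g_j|^2|P^\perp S|^2
 +|\hat g_j||h_j|\ud\|V_j\|=o(a_j^2),
\]
because $\hat g_j$ is uniformly small outside a set of measure $o(a_j^2)$. Thus
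\eqref{eq:hor} gives $a_j^{-2}PS\nabla F\|V_j\|\to\nabla w/2$, and
\eqref{eq:vert} gives $\Delta w=2\epsilon$. In particular, $w$ is a nonnegative
subharmonic function.

The set $\{|P^\perp S|>c\}$ has locally measure $O(a_j^2)$. So the integral of
$|\hat g_j|^2$ over it is $o(a_j^2)$, and it does not contribute to $\nabla w$.
Let $\epsilon_c\le\epsilon$ be the limit of
$a_j^{-2}|D\hat g_j\,S|^2\|V_j\|$ restricted to $\{|P^\perp S|\le c\}$. For
mollifications with a common kernel, H\"older's inequality gives
\[
 |\nabla w|^2\le4w\epsilon_c\le2w\Delta w .
\]
Hence $(w+\iota)^{1/2}$ is subharmonic for $\iota>0$, and its squared gradient
is at most $\epsilon_c$. In the limit, $v=w^{1/2}$ is a locally bounded
subharmonic function with $|\nabla v|^2\Hm^m\le\epsilon_c$. The mollifications of
$v$ decrease to $v$ and converge locally in $W^{1,2}$, so
\[
 \epsilon=\tfrac12\Delta(v^2)=|\nabla v|^2\Hm^m+v\lambda .
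\]
Therefore $\epsilon-\epsilon_c\le v\lambda$. This implies \eqref{eq:defect},
since $|P^\perp S|\le2|D\hat g_j\,S|$ on $A\cap\{|P^\perp S|>c\}$ for large $j$.
\end{proof}

\begin{remark}
Measure valued limits of height and tilt were used by Hirsch and Spolaor
\cite{HS23} and in \cite{OAI26b}. In the present argument \eqref{eq:defect}
takes the place of the signed excess theorem of \cite{OAI26a}.
\end{remark}

\begin{lemma}\label{lem:subharmonic}
Suppose $m\ge2$, $v$ is nonnegative and subharmonic in $\U(0,1/2)\subset\R^m$,
$\lambda=\Delta v$, $M(x,t)$ is the mean of $v$ over the sphere of radius $t$
about $x$, and $G\subset\B(0,1/32)$ is compact with $M(x,t)=O(t^{1/4})$ for
$x\in G$. Let $G_1=G\cap\{x:M(x,t)=O(t^3)\}$, let $0<\Gamma<\infty$, and put
\begin{gather*}
 N(x,t)=t^{-m-2}\textstyle\int_{\B(x,t)}(1-|\xi-x|^2/t^2)^2v(\xi)^2\ud\xi,\\
 Y(x,t)=t\,\partial_tN(x,t)+\Gamma t^{-m}\textstyle\int_{\B(x,2t)}v\ud\lambda
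 +\Gamma t^2 .
\end{gather*}

Then the following two statements hold.
\begin{enumerate}
\item One has $\lambda(G_1)=0=\Lm^m(G\setminus G_1)$. For each
$x\in G\setminus G_1$ there are arbitrarily small $\rho$ with
\begin{equation}\label{eq:doubling}
 0<M(x,2^{10}\rho)\lesssim\rho^{2-m}\lambda\,\B(x,\rho),
\end{equation}
the constant depending only on $m$.
\item Suppose $Y(x,t)\ge0$ for $x\in G$ and $0<t\le1/8$, and let $\delta>0$. Call
$\U(x',\rho)$ a \emph{neck ball} if $l=\rho^{-k}\lambda\,\U(x',\rho)$ is positive
and, for some $t$ with $12\rho\le t\le1/8$, one has $Y(\cdot,t)\le\delta l^2$ on
$\B(x',6\rho)$. Then $\lambda$ almost every point of $G$ lies in arbitrarily
small neck balls.
\end{enumerate}
\end{lemma}
\begin{proof}
Recall that $v$ vanishes on $G$, that $\sup_{\B(x,t/2)}v\lesssim M(x,t)$, and that
\[
 M(x,t)-M(x,s)=(m\al(m))^{-1}\textstyle\int_s^t\rho^{1-m}\lambda\,\B(x,\rho)\ud\rho .
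\]
So $\lambda\,\B(x,t)=O(t^{m+1})$ on $G_1$, whence $\lambda(G_1)=0$. At a Lebesgue
density point $x$ of $G$, the mean value inequality gives
$\sup_{\B(x,t)}v\le o(1)\sup_{\B(x,2t)}v$, so $x\in G_1$.

Let $x\in G\setminus G_1$ and $M_i=M(x,2^{-i})$. Then $M_i>0$, and
$M_{i-10}\le2^{30}M_i$ for infinitely many $i$. Given such an $i$, there is a
first $j\ge i$ with $M_{j+1}\le2^{-1/8}M_j$, because $M(x,t)=O(t^{1/4})$. Then
$M_{j-10}\le2^{32}M_j\lesssim M_j-M_{j+1}$. This proves (1).

If (2) fails, then for some $\rho_0$ the compact set $F$ of points of $G$ lying
in no neck ball of radius less than $\rho_0$ has positive $\lambda$ measure. By
(1), $\lambda\res G$ is singular to $\Lm^m$. So there is $x\in F\setminus G_1$
which is a point of $\lambda$ density one of $F$ and satisfies
$t^{-m}\lambda\,\B(x,t)\to\infty$. Take $\rho_i\to0$ as in \eqref{eq:doubling}, and
put
\[
 v_i(\xi)=v(x+\rho_i\xi)\big/\big(\rho_i^{2-m}\lambda\,\B(x,\rho_i)\big).
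\]
These functions are uniformly bounded on $\B(0,500)$, and
$\Delta v_i\,\B(0,1)=1$. Along a subsequence, $v_i\to v_\infty$ locally in
$\mathbf L_2$ on $\U(0,500)$, and the rescaled sets $F$ converge to a closed set
$F_\infty\ni0$. The measure $\lambda_\infty=\Delta v_\infty$ has mass at least $1$ on
$\B(0,1)$, and in $\B(0,50)$ it is supported in $F_\infty$.

Let $N_\infty$ be formed with $v_\infty$. After rescaling, the second summand of
$Y$ tends to $0$, since $v=0$ on $F$ and $F$ has density one at $x$. The third
tends to $0$, since $\rho_i^{-m}\lambda\,\B(x,\rho_i)\to\infty$. So, for fixed
$t\le10$, the rescaled $Y(\cdot,t)$ converge to $t\,\partial_tN_\infty(\cdot,t)$
uniformly on $\B(0,10)$. It follows that $N_\infty(x',\cdot)$ is nondecreasing
for $x'\in F_\infty\cap\B(0,10)$. Hence $v_\infty(\xi)\lesssim|\xi-x'|$ near such
$x'$.

Choose $\xi_0\in\B(0,2)$ with $v_\infty(\xi_0)>0$, and let $x'$ be a nearest point
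of $F_\infty$. Then $x'\ne\xi_0$, and $v_\infty$ is positive and harmonic in
$\U(\xi_0,|\xi_0-x'|)$. By Hopf's lemma it is bounded below in this ball by a
multiple of the distance to the boundary. The spherical means of $v_\infty$
about $x'$ are therefore comparable to the radius. So
$\lambda_\infty\,\B(x',\rho)\ge c\rho^k$ for all small $\rho$, with $c>0$
independent of $\rho$.

As $N_\infty(x',\cdot)$ is bounded and monotone, there is $t$ for which
$t\,\partial_tN_\infty(x',t)$ is as small as we please compared with $\delta c^2$.
By continuity the same holds on $\B(x',12\rho)$ for some $\rho<t/24$. Hence
$\U(x+\rho_ix',2\rho_i\rho)$ is a neck ball for large $i$. It carries a fixed
fraction of $\lambda\,\B(x,10\rho_i)$, so it meets $F$. This is a contradiction.
\end{proof}

\section{Points of zero density}\label{sec:covering}
The results of the preceding two sections are now combined into a covering
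lemma, which is then iterated.

\begin{lemma}\label{lem:covering}
Suppose $K$ is diffuse.

Then there is $r_0>0$ with the following property. If $y\in K$ and
$0<r\le r_0$, then $K\cap\B(y,r/32)$ is covered by a set of $\sigma$-finite
$\Hm^k$ measure and countably many balls $\B(y_i,r_i/32)$ with $y_i\in K$,
$r_i\le r$, and
\[
 \textstyle\sum_i\Phi(y_i,r_i)\le\tfrac12\Phi(y,r).
\]
\end{lemma}
\begin{proof}
Suppose the assertion fails for a sequence $(y_j,r_j)$ with $r_j\to0$. Use its
units and put $\varepsilon=E_1(0,1)$ and $a=E_2(0,1)$. Then $0<a\le\varepsilon$ by
\ref{lem:flux}. We construct the covering along a subsequence. Call
$(a\varepsilon)^{-1/2}\sum\Phi(y_i,r_i)$ the \emph{cost} of a family of balls.
Constants may depend on the sequence, but not on $j$ or on the parameters
$\Lambda$ and $\delta$ below.

If $\varepsilon$ stays away from $0$, then so does $a$, and \ref{lem:packing} with
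a small fixed $\tau$ gives the covering. So assume $\varepsilon\to0$.

\step1{Reference surfaces.}
Choose $P$ and $f$ with $[g]+|D^2f|^{3/2}\le2a$. After a rotation $P$ is
independent of $j$. Then $V\to Q\var(P)$ and $\Theta=Q$ on $K$.

Let $P'$ realise $\varepsilon$, so that $P'\to P$. The quadratic polynomial
$x\mapsto P'^\perp(x+f(x))$ has norm $O(\varepsilon)$ in
$\mathbf L_2(P_\#(\|V\|\res\B(0,1)))$. These measures converge to a multiple of
Lebesgue measure on a ball. So the coefficients of the polynomial are
$O(\varepsilon)$, and $|D^2f|\lesssim\varepsilon$.

By \eqref{eq:negl}, Lemma \ref{lem:blowup} applies and provides $u$, $v$,
$\lambda$ and $\hat g$. For $z\in K\cap\B(0,1/32)$ and $t\le1/4$ put
\[
 A(z,t)^2=t^{-m}\textstyle\int_{\B(z,t)}t^{-2}|g-g(z)|^2+|Dg\,S|^2\ud\|V\|,
\]
and define $\hat A$ in the same way with $\hat g$. Then
\begin{equation}\label{eq:sub}
 E_2(z,t)\lesssim\hat A(z,t)+at^{3/2}+a^2t,\qquad
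 E_1(z,t)\lesssim\hat A(z,t)+\varepsilon t,
\end{equation}
and the same holds with $A$. To see this, consider the level set of $\hat g$
through $z$, which is the graph of a harmonic map with $C^2$ norm
$O(\inf\{\varepsilon,a^{2/3}\})$ and third derivatives $O(a)$. Its mean curvature
is $O(a^2)$. Write it as a graph over its tangent plane at $z$. The second
derivatives are again $O(\inf\{\varepsilon,a^{2/3}\})$ and the third derivatives are
$O(a)$. So within $\B(z,t)$ it differs from the trace free part of its
osculating quadric by $O(at^3+a^2t^2)$ in height and by $O(at^2+a^2t)$ in slope.
Use this quadric for $E_2$ and the tangent plane for $E_1$.

\step2{Rough points.}
Given a large $\Lambda$, call $z\in K\cap\B(0,1/32)$ \emph{rough} if
\[
 \sup\{t^{3/4}A(z,t):0<t\le1/4\}>\Lambda a,
\]
and \emph{tame} otherwise. The supremum is finite. For rough $z$ choose
$t=t(z)$ attaining at least half of it.

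If $\Lambda$ and $j$ are large, then $640t\le1/4$. In fact, for any fixed $s$ and
large $j$, the number $sA(z,s)$ is comparable to $|g(z)|$ up to an error
$\Gamma(s)a$. If $640t>1/4$, roughness forces $|g(z)|\gtrsim\Lambda a$. For a
sufficiently small fixed $s$ and large $\Lambda$, $s^{3/4}A(z,s)$ then exceeds
$2t^{3/4}A(z,t)$, contrary to the choice of $t$.

Write $A=A(z,t)$. The choice of $t$ gives $A\ge\Lambda at^{-3/4}/2$ and
$A(z,s)\le2(t/s)^{3/4}A$ for $s\le1/4$. By \eqref{eq:sub}, $E_2(z,s)\lesssim A$ for
$t\le s\le640t$. We claim that, for large $j$,
\begin{equation}\label{eq:energy}
 t^mA^2\lesssim\mathscr E(z)=\textstyle\int_{\B(z,4t)}|Dg\,S|^2\ud\|V\| .
\end{equation}
Otherwise, along a sequence, $\mathscr E(z)=o(t^mA^2)$. Then the cone obtained
from $V_{z,4t}$ is tangent to $P$ everywhere, so it equals $Q\var(P)$ and
$A\to0$. By \eqref{eq:negl} at $(z,4t)$, Lemma \ref{lem:blowup} applies to
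$V_{z,4t}$, with reference $g-g(z)$ and normalisation $A$. As the normalised
tilt tends to $0$, the resulting functions $u$ and $v$ are constant. They are
not both zero, by the normalisation. Hence $A(z,\theta t)/A\to1/\theta$ for fixed
$\theta<1$, contradicting $A(z,\theta t)\le2\theta^{-3/4}A$ for small $\theta$.

By \ref{lem:growth}, $E_1(z,640t)\lesssim t^{-1/8}\varepsilon$. Therefore
\begin{align*}
 \Phi(z,640t)&\lesssim t^{m-1-1/16}A^{1/2}\varepsilon^{1/2}
 \lesssim\mathscr E(z)\,t^{-17/16}A^{-3/2}\varepsilon^{1/2}\\
 &\lesssim\mathscr E(z)\,t^{1/16}(\Lambda a)^{-3/2}\varepsilon^{1/2}.
\end{align*}
Apply the $5r$ lemma to the balls $\B(z,4t(z))$. Since the sum of
$\mathscr E(z)$ over disjoint balls is $O(a^2)$, the rough points are covered at
cost $O(\Lambda^{-3/2})$. Fix $\Lambda$ so that this is less than $1/4$.

\step3{Tame points.}
Along a subsequence the closures of the sets of tame points converge to a
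compact set $G\subset P\cap\B(0,1/32)$, or else these sets are empty and the
proof is complete. Suppose tame points $z_j$ converge to $x$. Then $g(z_j)/a$ is
bounded, and each of its limits $b$ satisfies
\[
 t^{-m}\textstyle\int_{P\cap\B(x,t)}v^2+Q|u-b|^2\ud\Hm^m\le\Lambda^2t^{1/2}
 \quad\text{for $t\le1/4$}.
\]
So $b=u(x)$, that is $\hat g(z_j)=o(a)$. Moreover $M(x,t)=O(t^{1/4})$, in the
notation of \ref{lem:subharmonic}. By \ref{lem:blowup}, for small $\rho$,
\[
 \limsup_{j\to\infty}a^{-1}\hat A(z_j,192\rho)\lesssim
 l(x,\rho)=\rho^{-1}M(x,2^{10}\rho).
\]
The ball $\B(z_j,6\rho)$ eventually contains all tame points near $\B(x,5\rho)$.
By \eqref{eq:sub} its cost, with $r_i=192\rho$, is eventually at most a multiple
of
\begin{equation}\label{eq:cost}
 \rho^k\big((l+\rho^{3/2})(la/\varepsilon+\rho)\big)^{1/2}
 \lesssim(a/\varepsilon)^{1/2}\rho^kl+(\rho^m\cdot\rho^kl)^{1/2}+\rho^{m+1/4},
\end{equation}
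where $l=l(x,\rho)$.

\step4{The monotonicity identity in the limit.}
In this step assume $\liminf a/\varepsilon>0$. Then $f/a+u$ subconverges to a
harmonic map $\bar u$. Let tame points $z_j$ converge to $x$, and let $t\le1/8$.
By \ref{lem:blowup} and Step 3,
\begin{gather*}
 a^{-2}|P^\perp(z-z_j)|^2\|V\|\to(v^2+Q|\bar u-\bar u(x)|^2)\Hm^m\res P,\\
 a^{-2}|P^\perp S|^2\|V\|\to\tfrac12\Delta(v^2)+Q|D\bar u|^2\Hm^m\res P .
\end{gather*}
Put $\varphi(s)=\sup\{1-s,0\}^3$ and
\[
 X_j=t^{-m}\textstyle\int\varphi(|z-z_j|^2/t^2)\ud\|V\|z
 -Q\int_P\varphi(|\xi|^2)\ud\Hm^m\xi .
\]
This is an average of $\vartheta(z_j,s)-Q$ over $0<s<t$ with positive weight. By
\eqref{eq:mono} and \ref{lem:growth},
$D(z_j,t/2)\lesssim X_j+o(a^2)$.

To compute $X_j$, expand $\varphi$ to first order about $|P(z-z_j)|^2/t^2$. The
remainder contributes $o(a^2)$ by \ref{rem:stray}. In the term of order zero
write $1=J+(1-J)$. Apply \ref{lem:proj} to $V$ in $\U(x,2t)$, rescaled, with
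fixed $s$ and $\omega=s\psi$. By \eqref{eq:defect}, the part with $J$ cancels the
second summand of $X_j$, up to $a^2$ times a multiple of
$t^{-m}\int_{\B(x,2t)}v\ud\lambda+o(1)$. By \eqref{eq:jac} and
\eqref{eq:defect} with $c\to0$, replacing $1-J$ by $|P^\perp S|^2/2$ causes an
error of the same kind. Up to these errors, $a^{-2}X_j$ converges to
\[
 t^{-m}\!\int_P\tfrac14\varphi\,\Delta(v^2)+t^{-2}\varphi'v^2
 \;+\;Qt^{-m}\!\int_P\tfrac12\varphi|D\bar u|^2
 +t^{-2}\varphi'|\bar u-\bar u(x)|^2,
\]
where $\varphi$ and $\varphi'$ are evaluated at $|\xi-x|^2/t^2$. Integration by
parts shows that the first integral equals $\frac32t\,\partial_tN(x,t)$. The
second vanishes for affine $\bar u$, and its terms of next order are odd, so it
is $O(t^2)$. With a suitable $\Gamma$ in the definition of $Y$, we conclude
\begin{equation}\label{eq:weiss}
 0\le\limsup_{j\to\infty}a^{-2}D(z_j,t/2)\lesssim Y(x,t).
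\end{equation}

\step5{Conclusion.}
One may assume that $a/\varepsilon$ converges. Split $G$ into three parts. The
first is $G_1$. If $a/\varepsilon\to0$, let $G_2=G\setminus G_1$ and
$G_3=\varnothing$. Otherwise fix a small $\delta>0$, let $G_3$ consist of the
points of $G\setminus G_1$ which lie in arbitrarily small neck balls, and let
$G_2$ be the rest. In the latter case $\lambda(G_2)=0$ by \eqref{eq:weiss} and
\ref{lem:subharmonic}\,(2). For each part, the $5r$ lemma gives disjoint small
balls whose open fivefold enlargements cover it.

For $G_1$ use balls with $l(x,\rho)\le\rho^{3/2}$. By \eqref{eq:cost} the total
cost is of order $\sum\rho^{m+1/4}$, which is as small as we please.

For $G_2$ use balls satisfying \eqref{eq:doubling}, so that
$\rho^kl\lesssim\lambda\,\B(x,\rho)$. Take them inside an open set $O\supset G_2$. By
\eqref{eq:cost} and H\"older's inequality, the total cost is of order at most
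\[
 (\lim a/\varepsilon)^{1/2}\lambda(O)+(\Hm^m(O)\lambda(O))^{1/2}+\Hm^m(O).
\]
This is as small as we please. Indeed, $\Hm^m(G_2)=0$ in both cases, and either
$a/\varepsilon\to0$ or $\lambda(G_2)=0$.

For $G_3$ use neck balls $\U(x',\rho)$. By \eqref{eq:weiss} and compactness, for
large $j$ all tame $z\in\B(x',6\rho)$ satisfy
$D(z,6\rho)\lesssim\delta l^2a^2$, where now $l=\rho^{-k}\lambda\,\U(x',\rho)$. Apply
\ref{lem:packing} with $\tau$ a suitable multiple of $\delta^{1/2}la$. Apart from a
set of finite $\Hm^k$ measure, these tame points are covered at a cost of order
$\delta^{1/2}\lambda\,\U(x',\rho)$. So the total cost is $O(\delta^{1/2})$.

Since $G$ is compact, finitely many of the enlarged balls cover it. For large
$j$ the corresponding families therefore cover all tame points, and the
parameters can be chosen so that their total cost is less than $1/4$. Together
with Step 2 this is the covering which was assumed not to exist.
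\end{proof}

\begin{theorem}\label{thm:zero}
The set $\{y:\dens^k(\mu,y)=0\}$ has $\mu$ measure zero.
\end{theorem}
\begin{proof}
It suffices to show $\mu(K)=0$ for diffuse $K$. By
\cite[2.10.19\,(1)]{Fed69}, subsets of $K$ of $\sigma$-finite $\Hm^k$ measure are
$\mu$ null. By \ref{lem:flux} and \eqref{eq:compare},
$\mu\,\B(y,r/32)\lesssim\Phi(y,r)$ for $y\in K$ and small $r$. Iterating
\ref{lem:covering} $i$ times gives
$\mu(K\cap\B(y,r/32))\lesssim2^{-i}\Phi(y,r)$.
\end{proof}

\section{The structure theorem}\label{sec:structure}
It remains to put the two cases together and to draw the consequences for sets
and functions.

\begin{theorem}\label{thm:main}
The structure theorem stated in the introduction holds.
\end{theorem}
\begin{proof}
By embedding $\R^n$ in $\R^{n+1}$ one may assume $m<n$. First let $m\ge2$. By
\ref{lem:typical}, \ref{thm:positive} and \ref{thm:zero}, the measure $\mu$ is
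$k$ rectifiable. So $\nu\mu=\eta\,\Hm^k\res B$ with $B$ and $\eta$ as asserted.

At $\mu$ almost every $y$, the point $y$ has $\mu$ density one in some
admissible set, and $\mu_{y,r}\to|\eta(y)|\Hm^k\res L$. Let $(C,Z)$ be a limit
of $(V_{y,r},W_{y,r})$. By \ref{lem:limits}, $L$ lies in the spine of $C$. So
$C=\sum q_i\var(L,u_i)$ and $Z=\sum p_i\var(L,u_i)$, with
$\eta(y)=-\sum p_iu_i$.

By \ref{thm:positive}, either $C$ is unique or all such $C$ are planar. In the
second case $C=\Theta(y)\var(P)$, where $P$ contains $L$ and the nonzero vector
$\eta(y)\in L^\perp$. So $C$ is unique in this case too. Only finitely many $Z$ are
then possible, and the set of limits of $W_{y,r}$ is connected. Hence $Z$ is
unique.

If $m=1$, apply what has been proved to the products of $V$ and $W$ with a
line. The singular part of the first variation of the second product is
$\nu\mu\times\Lm^1$. It is carried by a set of $\sigma$-finite $\Hm^1$ measure.
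Almost all slices of such a set are countable, so $\mu$ is purely atomic. The
blow-ups of the products are the products of the blow-ups, and the remaining
assertions follow.
\end{proof}

\begin{corollary}\label{cor:gauss}
Suppose $V$ satisfies the general hypothesis, $E$ is $\|V\|$ measurable, and
$V\,\partial E$ is representable by integration.

Then the structure theorem applies to $W=V\res E\times\G(n,m)$, and
\[
 V\,\partial E(\theta)=-\textstyle\int_B\eta\bullet\theta\ud\Hm^{m-1}
 \quad\text{for $\theta\in\mathscr D(U,\R^n)$}.
\]
At $\Hm^{m-1}$ almost all $y\in B$, the densities $\dens^m(\|V\|\res E,y)$ and
$\dens^m(\|V\|\res U\setminus E,y)$ are positive integer multiples of $1/2$, and
$|\eta(y)|$ is at most twice the smaller one.
\end{corollary}
\begin{proof}
One has $\delta W=-h\|W\|-V\,\partial E$. The two densities equal
$\frac12\sum p_i$ and $\frac12\sum(q_i-p_i)$. Since $\sum q_iu_i=0$, the nonzero
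vector $\eta(y)$ equals both $-\sum p_iu_i$ and $\sum(q_i-p_i)u_i$.
\end{proof}

\begin{corollary}\label{cor:coarea}
Suppose $V$ satisfies the general hypothesis, $f$ is a real valued $\|V\|$
measurable function, $E(t)=\{x:f(x)>t\}$, and the distribution
\[
 T(\phi)=\textstyle\int V\,\partial E(t)(\phi(\cdot,t))\ud\Lm^1t,\qquad
 \phi\in\mathscr D(U\times\R,\R^n),
\]
of \cite[8.1]{Men16} is representable by integration.

Then \ref{cor:gauss} applies to $E(t)$ for $\Lm^1$ almost all $t$. The resulting
rectifiable sets $B_t$ and vector fields $\eta_t$ satisfy
\begin{align*}
 T(\phi)&=-\textstyle\int\int_{B_t}\eta_t(x)\bullet\phi(x,t)\ud\Hm^{m-1}x\ud\Lm^1t,\\
 \textstyle\int g\ud\|T\|&=\textstyle\int\int_{B_t}g(x,t)|\eta_t(x)|\ud\Hm^{m-1}x\ud\Lm^1t
\end{align*}
whenever $\phi\in\mathscr D(U\times\R,\R^n)$ and $g$ is $\|T\|$ integrable.
\end{corollary}
\begin{proof}
Apply Lebesgue's differentiation theorem for a countable sequentially dense
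set of test fields. It shows that the slices of $T$ defined in
\cite[3.4]{Men16} equal $V\,\partial E(t)$ for almost all $t$. By that theorem,
almost all slices are representable by integration and $\|T\|$ is the integral
of their variation measures.
\end{proof}

\end{document}
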